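\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\II}{\mathrm{I}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\lev}{lev}

\begin{document}
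\title{The pointwise ergodic theorem for word metrics\\ on cocompact lattices of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gorodnik and Nevo proved pointwise ergodic theorems for lattices in simple Lie groups by averaging over the lattice points in balls of the ambient group. This paper treats the balls of the lattice's own Cayley graph. For every cocompact lattice in a simple Lie group of real rank at least two and every finite generating set, the ball averages converge almost everywhere, exponentially fast, in every weakly mixing action. For a non-cocompact lattice such as $\mathrm{SL}_d(\Z)$, the underlying spectral estimate is shown to be equivalent to a counting estimate for non-reductive subgroups.
\end{abstract}

\tableofcontents

\section{Introduction}

Birkhoff's theorem averages over intervals, and intervals are the balls of the Cayley graph of $\Z$. This suggests what an ergodic theorem for a group $\G$ with a finite symmetric generating set $S$ should say. Let $\ell$ denote word length and let $B_n$ and $S_n$ be the ball and the sphere of radius $n$. Given a probability-measure-preserving (pmp) action $\G\curvearrowright(X,\mu)$, put
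$$(\mathsf{A}_nf)(x)=\frac1{|B_n|}\sum_{g\in B_n}f(gx).$$
The {\bf ball averaging problem} asks whether $\mathsf A_nf$ converges almost everywhere. Its history is surveyed in \cite{Ne}.

Groups of polynomial growth satisfy the theorem in $L^1$ \cite{Ne}. Free groups were treated, along even radii, by Nevo and Stein \cite{NS} and by Bufetov \cite{Bu}. There are extensions to Fuchsian groups \cite{BKS} and, with an extra Ces\`aro average, to hyperbolic groups \cite{BN}. Riemannian balls in simple Lie groups satisfy the theorem in $L^p$ for $p>1$ \cite{MNS,Ne}. Tao \cite{T2} and Bowen and Burton \cite{BB} showed that $p=1$ must be excluded for free groups and for $\mathrm{PSL}_2(\R)$. Their examples have no spectral gap. This draws attention to groups with property (T), all of whose ergodic actions have one.

The basic discrete examples are the lattices of higher rank. Gorodnik and Nevo \cite{GN} proved exponentially fast pointwise theorems for them, using the lattice points in a ball of the Lie group. Those theorems do not apply to $B_n$, which may fill an exponentially small part of every such ball that contains it. Property (T) does not apply directly either: it controls random walks, and the uniform measure on $B_n$ need not be comparable to the law of one. I know of no published ergodic theorem, even in the mean, for an arbitrary word metric on such a lattice.

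\subsection{The main theorem}

Throughout, $G$ is a connected simple linear Lie group of real rank $r\ge2$. A unitary representation is {\bf weakly mixing} if it has no nonzero finite-dimensional subrepresentation. A pmp action is weakly mixing if its representation on $L^2_0(X,\mu)$ is.

\begin{thm}\label{main}
Let $\G$ be a cocompact lattice in $G$ and let $S$ be any finite symmetric generating set. There are $C,\delta>0$ such that
\begin{equation}\label{gap}
\Big\|\frac1{|B_n|}\sum_{g\in B_n}\pi(g)\Big\|\le Ce^{-\delta n}
\end{equation}
for all $n$ and all weakly mixing unitary representations $\pi$ of $\G$. Consequently, for $1<p<\infty$ there are $C_p,\delta_p>0$ such that in every weakly mixing pmp action
$$\Big\|\sup_n e^{\delta_pn}\Big|\mathsf A_nf-\int f\,d\mu\Big|\Big\|_p\le C_p\|f\|_p,$$
and $\mathsf A_nf\to\int f\,d\mu$ almost everywhere for every $f\in L\log L$. The same holds for spheres.
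\end{thm}

Some hypothesis on the action is needed: if the Cayley graph is bipartite, the averages oscillate in the resulting action on two points. In an arbitrary action, \eqref{gap} shows that for $f\in L^2$ only the maximal compact factor affects the limiting behavior.

Taking $\pi=\ell^2(\G/\La)$ shows that every subgroup $\La$ of infinite index satisfies $|\La\cap B_n|\le Ce^{-\delta n}|B_n|$. For hyperbolic Kazhdan groups such a growth gap is due to Coulon, Dal'Bo and Sambusetti \cite{CDS}. Skenderi and Yehuda \cite{SY} showed that for a product of two higher rank lattices it depends on the generating set, so the theorem is false for general semisimple $G$.

Cocompactness enters only through the following condition.
\begin{itemize}
\item[(P)] For every $C$ and all large $n$, each coset of each subgroup of $\G$ with non-reductive Zariski closure contains fewer than $n^{-C}|S_n|$ elements of $S_n$.
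\end{itemize}

\begin{thm}\label{criterion}
Let $\G$ be any lattice in $G$ and $S$ any finite symmetric generating set. Then \eqref{gap} holds for some $C,\delta>0$ if and only if {\rm(P)} holds. In that case all conclusions of Theorem \ref{main} hold.
\end{thm}

A cocompact lattice is arithmetic and comes from a $\mathbb Q$-anisotropic group \cite{Ma}. So all of its subgroups have reductive Zariski closure, (P) is vacuous, and Theorem \ref{criterion} implies Theorem \ref{main}. For $\mathrm{SL}_d(\Z)$, (P) amounts to counting the $g\in S_n$ that carry one given proper nonzero rational subspace to another. This paper does not verify (P) for any non-cocompact lattice.

\subsection{An outline of the proof}

If \eqref{gap} fails, a stationary random geodesic of maximal entropy is responsible (\S\ref{sec:reduction}). We cut such geodesics, insert group elements and glue the pieces together. Since the entropy was already maximal, the outcome cannot be new (\S\ref{sec:glue}). So a typical geodesic already contains many inserted random walks, and property (T) applies to those (\S\ref{sec:end}).

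The difficulty is that in higher rank gluing can be far from injective, because many word geodesics can run side by side along one flat. The core of the paper, \S\ref{sec:parallel}, shows that this forces the entropy to be as large as the volume growth of $G$ permits. In that case decay of matrix coefficients for $G$ gives the estimate directly. The argument requires that the endpoints of the geodesic avoid subvarieties, which is proved in \S\ref{sec:alg}.

Several ideas are borrowed. Counting insertions goes back to Kesten's pattern theorem \cite{Ke} and is standard in negative curvature \cite{AL,DY}. Gluing with generic connectors comes from \cite{AMS,Qu}. The passage from a product structure to full dimension by commutators is modeled on the high entropy method of Einsiedler and Katok \cite{EK}. Their hypothesis of invariance under a higher rank torus is replaced here by the presence of one parallel geodesic. We also use the flattening method of Bourgain and Gamburd \cite{BG}.

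\section{Reduction to random geodesics}\label{sec:reduction}

Here Theorem \ref{criterion} is deduced from a statement about stationary processes, Lemma \ref{key}.

For a summable function $q\ge0$ on $\G$ let $\|q\|_*=\sup_\pi\|(\pi\otimes\bar\pi)(q)\|$, the supremum being over weakly mixing $\pi$. The representation $\pi\otimes\bar\pi$ acts on Hilbert--Schmidt operators by conjugation. The norm can be computed from matrix coefficients between positive operators, and these are nonnegative. So $\|q\|_*$ is monotone in $q$. It is also submultiplicative under convolution and at most $\|q\|_1$. By Cauchy--Schwarz,
\begin{equation}\label{CS}
\|\pi(q)\|^2\le\|q\|_1\|q\|_*.
\end{equation}
Since $\pi\otimes\bar\pi$ has no invariant vectors, property (T) gives $\beta\in(0,1)$ with $\|\mu_S\|_*\le\beta$, where $\mu_S$ is the uniform measure on $S\cup\{1\}$.

Let $h=\lim n^{-1}\log|S_n|>0$. By submultiplicativity $|S_n|\ge e^{hn}$. Order $S$ and identify each element of $\G$ with the lexicographically first geodesic word representing it. From now on {\bf word} means a word of this kind. Subwords of words are words. Let $\Omega\subset S^\Z$ consist of the sequences all of whose finite blocks are words, and let $\sigma$ be the shift. For $W\subset S_n$ and a measure $\PP$ on $\Omega$, write $\PP(W)=\PP(\om_{[0,n)}\in W)$.

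\begin{defn}
A shift-invariant probability measure $\PP$ on $\Omega$ is {\bf contracting} if there is $\delta>0$ such that for arbitrarily large $n$ some $W\subset S_n$ has $\PP(W)>1/4$ and $\|1_W\|_*\le e^{(h-\delta)n}$.
\end{defn}

\begin{lem}\label{key}
If {\rm(P)} holds, every ergodic $\PP$ is contracting.
\end{lem}

\begin{proof}[Proof of Theorem \ref{criterion} from Lemma \ref{key}]
Applying \eqref{gap} to $\ell^2(\G/\La)$ gives (P), because $|S_n|\ge c|B_n|$ by non-amenability. Now assume (P).

Call $W\subset S_n$ {\bf efficient} if $2\|1_W\|_*^{1/5}|S_n|^{4/5}<e^{hn}$. Let $W^{(N)}$ be the set of words of length $N$ in which more than a quarter of the positions start a word of $W$. For one of the $n$ ways of cutting such a word into blocks of length $n$, more than a fifth of the blocks lie in $W$ once $N$ is large. So if $W$ is efficient,
\begin{equation}\label{parse}
\|1_{W^{(N)}}\|_*\le C\big(2\|1_W\|_*^{1/5}|S_n|^{4/5}\big)^{N/n}\le Ce^{(h-\delta)N}
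\end{equation}
with $C,\delta>0$ depending on $W$.

By Lemma \ref{key}, every ergodic measure gives mass more than $1/4$ to an efficient set. The same is true of every invariant measure. Indeed there are only countably many efficient sets, so by the ergodic theorem there are finitely many $W_i$ for which $\bigcup_iW_i^{(N)}$ has mass more than $1/4$ for all large $N$. This union is efficient by \eqref{parse}. By compactness, finitely many efficient sets $W_i$ serve all invariant measures. Limits of empirical measures of long words are invariant measures, so every sufficiently long word lies in some $W_i^{(N)}$. Hence $\|1_{S_N}\|_*\le Ce^{(h-\delta)N}$, and \eqref{CS} gives \eqref{gap} for spheres and balls.

By interpolation $\|\mathsf A_nf-\int f\|_p\le Ce^{-2\delta_pn}\|f\|_p$, and the maximal inequality follows on bounding the supremum by the sum. For $f\in L\log L$ let $f_n=f1_{\{|f|\le e^{\delta n/2}\}}$. Both $\sum\|\mathsf A_nf_n-\int f_n\|_2$ and $\sum\|f-f_n\|_1$ are finite, which gives convergence almost everywhere.
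\end{proof}

The rest of the paper assumes (P) and proves Lemma \ref{key}. If the entropy of $\PP$ is less than $h$, then $\PP$ is contracting by the Shannon--McMillan--Breiman theorem. So {\em from now on $\PP$ is ergodic with entropy $h$}.

\section{Geometric preliminaries}\label{sec:geom}

We fix notation, bound the growth of balls, and dispose of the case of full entropy.

Let $o$ be a point of the symmetric space, $K$ its stabilizer, and $A=\exp\fa$ a maximal split torus whose orbit $Ao$ is a flat. Let $\fg_\alpha$ be the root spaces. Put $|g|=d(o,go)$ and call $|g^{-1}g'|$ the distance from $g$ to $g'$. At most $Ce^{CR}$ elements of $\G$ have $|g|\le R$. Exponentially small distances, in $G$ or between flags, refer to fixed Riemannian metrics. For $w\in\fa$ let $P_w$ be the parabolic subgroup whose roots are those with $\alpha(w)\ge0$.

In a suitable basis of $\fg$ the entries of $\Ad\G$ lie in a number field \cite{Ma}, and those of $\Ad B_n$ have logarithmic height $O(n)$. A nonzero number of such height has absolute value between $e^{-Cn}$ and $e^{Cn}$.

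A {\bf form} on a flag variety, or on a product of flag varieties, is a homogeneous polynomial in the Pl\"ucker coordinates of the parabolic subalgebras, evaluated on unit vectors and scaled to have supremum $1$.

\begin{lem}\label{connect}
Let $P^\pm$ be opposite parabolic subgroups and $U$ the unipotent radical of $P^-$. Given $D$ and $\eta>0$, there are a finite set $\Sigma\subset\G$ and $\delta>0$ with the following property. For all $k\in K$, $\xi\in G/P^+$ and polynomials $f$ on $U$ of degree at most $D$ and norm $1$, all but $\eta|\Sigma|$ elements $s\in\Sigma$ satisfy $s\xi=kuP^+$ with $u\in U$, $|u|\le1/\delta$ and $|f(u)|\ge\delta$.
\end{lem}

\begin{proof}
The $s$ for which $u$ does not exist or $f(u)=0$ lie in a hypersurface of bounded degree. As $\G$ is Zariski dense, it has arbitrarily large finite subsets in general position, which meet each such hypersurface in boundedly many points. Compactness of the set of triples $(k,\xi,f)$ provides $\delta$.
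\end{proof}

\begin{lem}\label{poly}
$|B_n|\le Cn^re^{hn}$.
\end{lem}

\begin{proof}
Take $P^\pm$ minimal. For $x,y\in B_n$ choose $s\in\Sigma$ such that $x^{-1}P^-$ and $syP^+$ are uniformly opposite. Then $x$ lies within bounded distance of the flat joining $P^-$ to $xsyP^+$. Only $O(n^r)$ elements of $B_n$ are that close to a given flat, so $|B_n|^2\le Cn^r|B_{2n}|$. Thus $c_n=|B_n|/(C(2n)^re^{hn})$ satisfies $c_{2n}\ge c_n^2$. It grows subexponentially, so $c_n\le1$.
\end{proof}

A sequence $\om\in\Omega$ defines a path $x_t=x_t(\om)$ by $x_0=1$ and $x_{t+1}=x_t\om_t$. The multiplicative ergodic theorem \cite{Ka,Fi} provides a dominant $v\in\fa$ and, for almost every $\om$, a frame $y(\om)\in G$ such that
\begin{equation}\label{track}
|(y(\om)a_t)^{-1}x_t|=o(|t|)\quad(t\to\pm\infty),\qquad\text{where }a_t=\exp(tv).
\end{equation}
Since $h>0$, we have $v\neq0$. Let $Q^\pm=P_{\pm v}$ and $Z=Q^+\cap Q^-$. Let $U$ and $\bar U$ be the unipotent radicals of $Q^-$ and $Q^+$ respectively. The frame is unique modulo $Z$, and $x_t\,y(\sigma^t\om)\in y(\om)Z$. The flag $\xi^+=y(\om)Q^+$ depends only on the future $\om_{\ge0}$, and $\xi^-=y(\om)Q^-$ only on the past $\om_{<0}$. Put
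$$\chi=\sum_{\alpha(v)>0}\alpha(v)\dim\fg_\alpha .$$

Two geodesic segments that stay close are related as follows. If $|g|\le R$, $|a_T^{-1}ga_T|\le R$ and $T\ge C(R+1)$, then
\begin{equation}\label{fellow}
g=uz\bar u\in UZ\bar U\qquad\text{with}\qquad|a_T^{-1}ua_T|,\ |z|,\ |\bar u|\le C(R+1).
\end{equation}
Indeed the off-diagonal blocks of $\Ad(a_{T/2}^{-1}ga_{T/2})$ are exponentially small, so this element almost fixes $Q^-$ and $Q^+$. From \eqref{track} and \eqref{fellow} we get the following, outside events of probability $o(1)$.
\begin{itemize}
\item[(S1)] The word $\om_{[0,n)}$ determines $\xi^+$ up to $e^{-cn}$. It confines $\xi^+$ to a box of volume $e^{-\chi n+o(n)}$ whose sides are at least $e^{-Cn}$.
\item[(S2)] Knowing $\xi^+$ up to $e^{-Cn}$ leaves $e^{o(n)}$ choices for $\om_{[0,n)}$.
\end{itemize}

A subset of $\Omega$ is {\bf uniform} if on it $y(\om)$ is bounded, \eqref{track} holds uniformly, and the triples $(\sigma^t\om,\xi^-(\sigma^t\om),\xi^+(\sigma^t\om))$, $t\ge0$, equidistribute uniformly. By Egorov's theorem there are uniform sets of measure arbitrarily close to $1$.

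\begin{lem}\label{haar}
If $\chi\le h$, then $\PP$ is contracting.
\end{lem}

\begin{proof}
We induce to $G$, as in \cite{GN}. Let $W$ consist of the words of length $n$ whose Cartan projection is within $\eps n$ of $nv$, so that $\PP(W)\to1$. Let $O$ be a small neighborhood of $1\in G$ and $F=KO^{-1}WOK$. The volume of $F$ is at most $e^{(\chi+C\eps)n}$ for large $n$. The representation $\tau$ of $G$ induced from $\pi\otimes\bar\pi$ has no invariant vectors. So its coefficients between $K$-fixed unit vectors are at most $Ce^{-c|g|}$, where $C,c$ depend only on $G$ \cite{Oh}. Hence $\|\tau(1_F)\|\le Ce^{(\chi-c|v|+C\eps)n}$.

For a positive operator $T$ let $f_T$ be the induced vector that equals $T$ on $O$ and vanishes off $\G O$. By positivity,
$$\langle\tau(1_F)f_T,f_{T'}\rangle\ge\mathrm{vol}(O)^2\sum_{g\in W}\langle(\pi\otimes\bar\pi)(g)T,T'\rangle.$$
Therefore $\|1_W\|_*\le Ce^{(\chi-c|v|+C\eps)n}$. Now take $\eps$ small.
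\end{proof}

\section{Escaping subvarieties}\label{sec:alg}

The goal of this section is Proposition \ref{nonconc}, which says that the flags $\xi^\pm$ are rarely near a subvariety.

\begin{defn}
A probability measure $\nu$ on a flag variety is {\bf non-concentrated} if for every $D$ there is $\kappa>0$ with the following property. There are sets $\Xi$ of measure arbitrarily close to $1$ such that $\nu(\Xi\cap\{|f|\le\rho\})\le C_\Xi\,\rho^\kappa$ for all $\rho>0$ and all forms $f$ of degree $D$.
\end{defn}

This property passes to equivariant images. By Fubini's theorem it passes to finite products, with $\Xi$ a product set.

\begin{prop}\label{nonconc}
The laws of $\xi^+$ and $\xi^-$ are non-concentrated.
\end{prop}

Call a family of subsets of $\G$ {\bf large} if for some $C$ and infinitely many $n$, one of its members contains at least $n^{-C}e^{hn}$ elements of $S_n$.

\begin{lem}\label{cosets}
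The family of cosets of subgroups that are not Zariski dense is not large.
\end{lem}

\begin{proof}
Suppose that $W\subset S_N$ lies in one such coset and $|W|\ge N^{-C}e^{hN}$, with $N$ arbitrarily large. Put $\eps=1/(4r)$.

\medskip\noindent{\bf Step 1: a marker of small norm.} Let $I\subset[0,N)$ be an interval. The $I$-class of $w\in W$ is the set of $w'\in W$ that agree with $w$ outside $I$. Let $\La_I(w)$ be the group generated by the elements $w'w^{-1}$ with $w'$ in this class, and let $\cA_I(w)$ be the linear span of $\Ad\La_I(w)$. These depend only on the class and increase with $I$.

Consider nested partitions of $[0,N)$ into intervals of lengths $m_j\asymp N^{\eps^j}$, for $1\le j\le10(\dim G)^2+1$. By monotonicity of dimension there is $j$ such that, for at least $90\%$ of the pairs $(w,t)$, the intervals of levels $j$ and $j+1$ containing $t$ give the same algebra. Call such pairs good, and put $M=m_j$. By Lemma \ref{poly} an interval of level $j$ has at most $N^Ce^{h(N-M)}$ classes. So some class $W'$ of level $j$ has at least $M^{-C'}e^{hM}$ elements, and at least half of its pairs are good. Here $C'$ does not depend on $N$. Remove the common prefix and suffix and regard $W'$ as a subset of $S_M$. Let $\La$ and $\cA$ be its group and algebra.

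The group $\La$ is infinite, because finite subgroups of $\G$ have bounded order. It is not Zariski dense, and by (P) its closure is reductive. The Lie algebra of the closure is a proper nonzero $\cA$-invariant subspace of $\fg$. Hence $\mathfrak l=\{X\in\fg:\ad X\in\cA\}$ is neither $0$ nor $\fg$. Some Cartan involution preserves the closure of $\La$ \cite{Mo}, and therefore preserves $\mathfrak l$. So the Killing form is nondegenerate on $\mathfrak l$. Let $\Pi\in\mathrm{End}(\fg)$ be the Killing-orthogonal projection onto $\mathfrak l$, and let $G$ act on $\mathrm{End}(\fg)$ by conjugation.

If $(w,t)$ is good and $x_t$ is the prefix of $w$ of length $t$, the algebra $x_t^{-1}\cdot\cA$ is generated by elements of word length $O(M^\eps)$. The projection $\Pi_t=x_t^{-1}\cdot\Pi$ is obtained from boundedly many of them by linear algebra. The height bound gives $\|\Pi_t\|\le e^{CM^\eps}$.

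\medskip\noindent{\bf Step 2: the marker detects every simple root.} Let $P^\pm$ be opposite minimal parabolic subgroups containing $A$, let $U_0$ be the unipotent radical of $P^-$, and let $\alpha$ be a simple root of $U_0$. The $U_0$-conjugates of $\fg_\alpha$ span the nilradical $\mathfrak u_\alpha$ of a maximal parabolic subalgebra. An element of $\mathrm{End}(\fg)$ killed by $\mathfrak u_\alpha$ is the sum of a $G$-invariant element and an element that strictly raises the associated grading. So it has the characteristic polynomial of a real or complex scalar. Since $\Pi_t$ has the eigenvalues $0$ and $1$, the distance from $k^{-1}\cdot\Pi_t$ to such elements is at least $e^{-CM^\eps}$, for every $k\in K$.

Consequently $\|X\cdot u^{-1}k^{-1}\cdot\Pi_t\|\ge e^{-CM^\eps}$ for some unit $X\in\fg_\alpha$ and some bounded $u\in U_0$. So there is a weight $\lambda$ such that the components of weights $\lambda$ and $\lambda+\alpha$ of the polynomial map $u\mapsto u^{-1}k^{-1}\cdot\Pi_t$ both have norm at least $e^{-CM^\eps}$.

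\medskip\noindent{\bf Step 3: too many products.} Fix a large integer $m$. Take $w\in W'$ and good times $t_1<\dots<t_m$. There are at least $cM^m|W'|$ choices. Cut $w$ at these times into $w_0\cdots w_m$, and form
$$g=w_0s_1w_1\cdots s_mw_m=p_is_iq_i,\qquad s_i\in\Sigma.$$
Write $p_i^{-1}P^-=k_iP^-$ with $k_i\in K$, and $s_iq_iP^+=k_iu_iP^+$ with $u_i\in U_0$. Neither $k_i$ nor $q_i$ depends on $s_i$. So by Lemma \ref{connect} and a union bound over independent random $s_i$, we can arrange that every $u_i$ is bounded and that the components of $u_i^{-1}k_i^{-1}\cdot\Pi_{t_i}$ singled out in Step 2 have norm $e^{O(M^\eps)}$.

We now recover the pieces from $g$, the $s_i$ and the chosen weights. Each $p_ik_iu_i$ carries $(P^-,P^+)$ to $(P^-,gP^+)$. So it equals $y\exp(b_i)k_i'$, where $y$ depends only on $g$, $b_i\in\fa$, and $k_i'\in K$ centralizes $A$. Suppose $w_0,\dots,w_{i-2}$ are known. Then $p_i\cdot\Pi_{t_i}$ is known, since it equals $p_{i-1}s_{i-1}\cdot\Pi_{t_{i-1}}$, or $\Pi$ when $i=1$. Comparing the two components in
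$$y^{-1}p_i\cdot\Pi_{t_i}=\exp(b_i)k'_iu_i^{-1}k_i^{-1}\cdot\Pi_{t_i}$$
determines $\alpha(b_i)$ up to $O(M^\eps)$ for every simple $\alpha$. This leaves $O(M^{r\eps})$ choices for $p_i$, and so for $w_{i-1}$.

Therefore $B_{M+O(1)}$ has at least $cM^{3m/4-C'}e^{hM}$ elements. For large $m$ this contradicts Lemma \ref{poly}.
\end{proof}

\begin{lem}\label{subspaces}
Let $\tau$ be a rational representation of $G$. The family of sets $\tau^{-1}(V)\cap\G$, with $V$ a proper subspace of the span of $\tau(G)$, is not large.
\end{lem}

\begin{proof}
Otherwise take the least dimension for which the family is large. Cut the words in $\tau^{-1}(V)\cap S_n$ into halves $xy$. By Lemma \ref{poly} and Cauchy--Schwarz, a proportion $n^{-C}$ of the pairs $(y,y')$ have the property that $V\tau(y)^{-1}\cap V\tau(y')^{-1}$ contains $\tau(x)$ for a proportion $n^{-C}$ of the $x$. By minimality the two subspaces then coincide. So $y^{-1}y'$ lies in the right stabilizer of $V$, a proper algebraic subgroup. This contradicts Lemma \ref{cosets}.
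\end{proof}

\begin{proof}[Proof of Proposition \ref{nonconc}]
By symmetry it suffices to treat $\xi^+$. We first show that its conditional law given the past almost surely gives no mass to any hypersurface. If not, there is a form $f$ of fixed degree, depending measurably on the past, with $\PP(f(\xi^+)=0)=p>0$.

Let $w=\om_{[0,n)}$ and $N=C_1n$. Condition on the $\sigma$-algebra $\mathcal G$ generated by $\om_{<0}$ and $\om_{[n,n+N)}$. By Lemma \ref{poly},
$$\HH(w\mid\mathcal G)\ge h(n+N)-\log|S_N|\ge\log|S_n|-C\log n.$$
By (S1), $\mathcal G$ determines a flag $\eta$ that is usually within $e^{-cN}$ of $\xi^+(\sigma^n\om)$. So $|f(w\eta)|\le e^{Cn-cN}$ with probability at least $p/2$. By the entropy bound, for some value of $(f,\eta)$ this inequality holds for $n^{-C}e^{hn}$ words $w$. It says that $\tau(w)$ is within $e^{Cn-cN}$ of a hyperplane of the span of $\tau(G)$, where $\tau$ is a symmetric power of an exterior power of $\Ad$. The determinants formed from these $\tau(w)$ are then at most $e^{Cn-cN}$ and have height $O(n)$. So they vanish if $C_1$ is large. This contradicts Lemma \ref{subspaces}.

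Now fix $D$. By compactness and (S1) there are $\delta>0$, an integer $m$ and a flag $\eta$ depending on $\om_{[0,m)}$ such that, with probability more than $0.9$, both of the following hold for all forms $f$ of degree $D$:
$$\PP\big(|f(\eta)|\le2\delta\mid\om_{<0}\big)\le\tfrac12,\qquad|f(\eta)|\le|f(\xi^+)|+\delta.$$
By the ergodic theorem there is an event $\Omega_1$ of probability close to $1$ on which, for all large $J$, these hold at more than $0.8J$ of the times $t<Jm$ in some residue class modulo $m$.

Let $f_t$ be the form obtained by normalizing $f\circ x_t$. It depends only on $\om_{<t}$. If $|f(\xi^+)|\le\delta e^{-CJm}$, then $|f_t(\xi^+(\sigma^t\om))|\le\delta$ for all $t<Jm$. On $\Omega_1$ this forces $|f_t(\eta(\sigma^t\om))|\le2\delta$ at $0.8J$ times of one residue class, at each of which that event has conditional probability at most $1/2$. By Azuma's inequality this has probability at most $me^{-cJ}$. Finally let $\Xi$ be the set where $\PP(\Omega_1\mid\xi^+)\ge1/2$.
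\end{proof}

\section{Parallel geodesics}\label{sec:parallel}

We show that if $h<\chi$, a typical geodesic has no typical companion running parallel to it at a large distance. Fix a uniform set $\Omega_0$.

\begin{defn}
Let $\eps>0$, let $d$ be a positive integer and put $T=\lfloor d/\eps\rfloor$. An {\bf $\eps$-ladder of width $d$} consists of $\om,\om'\in\Omega_0$, $\gamma\in\G$, $y\in G$ and $u\in\fa$, with $u\perp v$ and $|u|=d$, such that for $0\le t\le T$
$$|(ya_t)^{-1}x_t(\om)|\le\eps d\qquad\text{and}\qquad|(y\exp(u)a_t)^{-1}\gamma x_t(\om')|\le\eps d.$$
Its {\bf side} is the word $\om_{[0,T)}$.
\end{defn}

\begin{prop}\label{ladders}
If $h<\chi$, there are $\eps,\delta>0$ such that for all large $d$ at most $e^{(h-\delta)T}$ words are sides of $\eps$-ladders of width $d$.
\end{prop}

\subsection{Entropy at exponentially small scales}

For a random flag or tuple of flags $\xi$, let $[\xi]_n$ be its cell in a partition into cubes of side about $e^{-n}$. Every homogeneous space of $G$ used below is an orbit of tuples of flags, so the notation applies to it. Random points may depend on $n$. They will all be {\bf tame}: with probability $1-o(1)$ they have a representative $g$ with $|g|=o(n)$. Near such points equivariant maps distort distances by at most $e^{o(n)}$. Such distortions, and events of probability $o(1)$, change entropies by $o(n)$.

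Say that $\xi$ and $\eta$ are {\bf independent at scale $n$} if $\II([\xi]_n;[\eta]_n)=o(n)$, and define conditional independence likewise. If $\eta$ is the image of $\xi$ under an equivariant map with $k$-dimensional fibers, say that $\xi$ is {\bf full over $\eta$} at scale $n$ if $\HH([\xi]_n\mid[\eta]_n)=kn-o(n)$. These properties say that the law has relative entropy $o(n)$ with respect to a product law or a fiberwise uniform law. We use them through the following elementary fact.
\begin{itemize}
\item[(E)] If $p_n$ has relative entropy $o(n)$ with respect to $q_n$ and $q_n(F_n)\le e^{-cn}$, then $p_n(F_n)\to0$.
\end{itemize}
Recording whether a flag lies in the set $\Xi$ adds only $O(1)$ to these relative entropies. So (E) can be combined with non-concentration.

\begin{lem}\label{flat}
Let $L$ be a semisimple real algebraic group. There is $D$ such that for all $\kappa,\eta>0$ there are $k$ and $\eps>0$ for which the following holds for small $\delta$. Let $\mu_1,\dots,\mu_k$ be measures of mass at most $1$ on a fixed compact subset of $L$. Assume $\mu_i\{|f|\le\rho\}\le\delta^{-\eps}\rho^\kappa$ for all $\rho\ge\delta$ and all polynomials $f$ on $L$ of degree at most $D$ and norm $1$. Then $\mu_1*\dots*\mu_k$, smoothed at scale $\delta$, has $L^2$-norm at most $\delta^{-\eta}$.
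\end{lem}

\begin{proof}
This is the flattening argument of \cite{BG} (for simple $L$ see \cite[Lemma 4.1]{BIS}), run with the product theorem of He and de Saxc\'e \cite[Theorem 1.2]{HS}. Write $N(\cdot,\rho)$ for covering numbers. That theorem gives a neighborhood $O$ of $1$ and, for each $\kappa'>0$, a number $\eps'>0$ such that $N(FFF,\delta)\ge\delta^{-\eps'}N(F,\delta)$ for small $\delta$ and every $F\subset O$ with these properties:
\begin{itemize}
\item $N(F,\delta)\le\delta^{\kappa'-\dim L}$;
\item modulo any proper closed connected normal subgroup, $N(F,\rho)\ge\delta^{\eps'}\rho^{-\kappa'}$ for $\rho\ge\delta$;
\item $F$ is not within $\delta^{\eps'}$ of a proper closed connected subgroup.
\end{itemize}
Choose $D$ so that each coset of each proper closed connected subgroup lies in a hypersurface of degree at most $D$. Let $\mu,\mu'$ satisfy the hypothesis, and suppose the larger of their smoothed norms is $M\ge\delta^{-\eta}$. Suppose $\mu*\mu'$ has smoothed norm at least $\delta^\eps M$. The Balog--Szemer\'edi--Gowers theorem \cite[\S6]{T1} then yields a $\delta^{-O(\eps)}$-approximate subgroup $F$ at scale $\delta$, of volume at most $\delta^{-O(\eps)}M^{-2}$, with a translate of $\mu$-measure at least $\delta^{O(\eps)}$. Replacing $F$ by $FF\cap O$, we may assume $F\subset O$. For small $\eps$ this contradicts the product theorem. The hypothesis passes to convolutions, so each doubling of $k$ gains a factor $\delta^\eps$ until the norm is below $\delta^{-\eta}$.
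\end{proof}

\begin{lem}\label{holonomy}
Let $R^\pm=LU^\pm$ be opposite proper parabolic subgroups of $G$, and let $L_1$ be a parabolic subgroup of $L$. Let $\bt$ be a tame random point of $G/L_1$ and put $\eta^\pm=\bt R^\pm$. Assume that the law of $(\eta^-,\eta^+)$ does not depend on $n$ and has non-concentrated marginals. Assume that at scale $n$, $\eta^+$ is independent of $\bt U^-\in G/L_1U^-$ and $\eta^-$ is independent of $\bt U^+\in G/L_1U^+$. Then $\bt$ is full over $(\eta^-,\eta^+)$.
\end{lem}

\begin{proof}
Define a Markov chain $\bt_0,\dots,\bt_m$ by redrawing $\bt$ from its conditional law given $[\bt U^-]_n$ and given $[\bt U^+]_n$, alternately. Each $\bt_i$ has the law of $\bt$. Step $i$ produces one new flag $\eta_i$, independent at scale $n$ of everything earlier. So at that scale $(\bt_0,\eta_1,\dots,\eta_m)$ has relative entropy $o(n)$ with respect to the product of its marginals. If $\bt_0=gL_1$, then up to an error $e^{-n+o(n)}$ we have $\bt_m=gu_1\cdots u_mL_1$, where the $u_i$ lie alternately in $U^-$ and $U^+$ and are determined by $g$ and the flags.

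The groups $U^\pm$ generate $G$. Choose an even $m_0$ such that the products $u_1\cdots u_{m_0}$ are Zariski dense, and take $m=km_0+2$. Under the product law, condition on $\bt_0$ and on the pairs $(\eta_{jm_0+1},\eta_{jm_0+2})$ for $0\le j\le k$, and choose a frame $g_j$ for each pair. Passing through the intermediate flags carries $g_{j-1}$ to $g_jl_j$ with $l_j\in L$. The $l_j$ are independent, and $\bt_m$ is $g_kl_k\cdots l_1$ applied to a fixed point of $L/L_1$.

The element $l_j$ is a rational function of the intermediate flags, and by the choice of $m_0$ this function is dominant for generic end pairs. So pulling back polynomials of degree at most $D$ is injective unless a certain form in the four end flags vanishes. Restrict to the event that all flags lie in the sets $\Xi$ and consecutive flags are uniformly opposite. Its probability for the actual chain is as close to $1$ as we like. On it the $l_j$ are bounded. Outside a set of exponentially small product measure, the form just mentioned is at least $e^{-\eps n/2}$ for every $j$. Then the images of the $l_j$ in the adjoint group of $L$ satisfy the hypothesis of Lemma \ref{flat} with $\delta=e^{-n}$, and with $\kappa$ independent of $k$.

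Fix $\theta>0$, and choose $k,\eps$ from Lemma \ref{flat} with $\eta=\theta/4$. By Cauchy--Schwarz, any set of $e^{(\dim L/L_1-\theta)n}$ cells determined by the last two flags contains $\bt_m$ with exponentially small product probability, on our event. By (E), the probability that $\bt$ lies in such a set tends to $0$. This is fullness.
\end{proof}

\subsection{From ladders to independence}

Suppose the conclusion of Proposition \ref{ladders} fails. We will deduce that $h\ge\chi$. There are $\eps\to0$ and $d\to\infty$ for which the number of sides is at least $e^{(h-o(1))T}$. We may take $d$ so large that the error in \eqref{track} on $\Omega_0$ is $o(d)$ for $t\le T$. Choose a ladder for each side. There are only $e^{O(d)}=e^{o(T)}$ choices for $\gamma$ and for $u$ up to bounded error. So we may assume that $\gamma$ and $u$ are the same for all the chosen ladders, and that $u/d$ converges to a unit vector $u_0\perp v$. Pick one of these ladders uniformly at random.

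Put $Z_\pm=Z\cap P_{\pm u_0}$ and $Z_0=Z_+\cap Z_-$. The {\bf slope} of a root $\alpha$ of $U$ is $\alpha(u_0)/\alpha(v)$. If $\theta$ is not a slope, let $U_{<\theta}$ and $U_{>\theta}$ be the subgroups of $U$ whose roots have slope less than $\theta$ and greater than $\theta$. For $w_\theta=u_0-\theta v$ we have
$$Q^-\cap P_{w_\theta}=Z_+U_{<\theta},\qquad Q^-\cap P_{-w_\theta}=Z_-U_{>\theta}.$$

\medskip\noindent{\bf Step 1: two stationary limits.} Let $g_t=x_t(\om)^{-1}ya_t$ and $g'_t=(\gamma x_t(\om'))^{-1}y\exp(u)a_t$. Both have size $o(d)$. By \eqref{fellow}, for $d\le t\le T-d$ the flags $g_tQ^\pm$ are exponentially close to $\xi^\pm(\sigma^t\om)$. Choose $t$ uniformly. Since $Z/Z_+$ is compact, the law of $(\sigma^t\om,g_tZ_+)$ converges along a subsequence. Write $(\om,\bz)$ for a sample of the limit. Then $\om$ has law $\PP$, $\bz Q^\pm=\xi^\pm(\om)$, and the law is invariant under $(\om,\bz)\mapsto(\sigma\om,\om_0^{-1}\bz)$. In the same way $(\sigma^t\om',g'_tZ_-)$ has a limit $(\om',\bz')$.

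\medskip\noindent{\bf Step 2: an entropy inequality.} We claim that for every $\theta$ that is not a slope,
\begin{equation}\label{two}
h\le\HH(\om_0\mid\om_{<0},\bz P_{w_\theta})+\HH(\om'_0\mid\om'_{<0},\bz'P_{-w_\theta}).
\end{equation}
Reveal the letters of the two paths of the ladder alternately, so that the first is at time $t$ when the second is at time $t'=t-\lfloor\theta d\rfloor$. The unmatched letters carry entropy $O(d)=o(T)$. The letters already revealed determine
$$x_t(\om)^{-1}\gamma x_{t'}(\om')=g_t\exp\big(dw_\theta+o(d)\big)(g'_{t'})^{-1}.$$
The Cartan decomposition of this element determines $g_tP_{w_\theta}$ and $g'_{t'}P_{-w_\theta}$ up to $e^{-cd}$. The total entropy revealed is at least $(h-o(1))T$. In the chain rule, condition each letter only on the preceding $M$ letters of its own path and on the cell of its flag in a finite partition with null boundaries. Average over $t$ by concavity and pass to the limit. Then let $M\to\infty$ and refine the partition. This proves \eqref{two}.

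\medskip\noindent{\bf Step 3: $\bz$ and $\bz'$ are full over $(\xi^-,\xi^+)$.} This is vacuous if $Z_0=Z$. The point $\bz U$ refines the flag $\xi^-$, with fiber $Z/Z_+$. The group $a_t$ acts trivially on $Z/Z_+$. So by \eqref{track}, moving this fiber along the path for time $t$ distorts it by $e^{o(t)}$.

Given the past, specifying $\bz U$ up to $e^{-\eta M}$ costs entropy $O(\eta M)$. This information and $\om_{<t}$ determine $x_t^{-1}\bz U$ up to $o(1)$ with high probability, for all $t\le M$. The chain rule gives $\HH(\om_0\mid\om_{<0},\mathcal P(\bz U))\ge h-O(\eta)$ for every finite partition $\mathcal P$ with null boundaries. Hence $\HH(\om_0\mid\om_{<0},\bz U)=h$, and
$$\II(\om_{[0,n)};\om_{<0},\bz U)=\HH(\om_{[0,n)})-hn=o(n).$$
By (S1), $\xi^+$ is independent of $\bz U$ at scale $n$. Reversing time, $\xi^-$ is independent of $\bz\bar U$. Lemma \ref{holonomy} applies with $R^\pm=Q^\pm$ and $L_1=Z_+$. The same argument works for $\bz'$.

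\medskip
Fix constants $C_2\gg C_1\gg1$. Couple the two limits so that they have the same cell $[\xi^-,\xi^+]_{C_2n}$ and are conditionally independent given it. They give two flags of $Z$, each full given the other. By (E), with high probability these are opposite, and at distance $e^{-o(n)}$ from not being so. They therefore determine a tame random point $\bx\in G/Z_0$ over $(\xi^-,\xi^+)$, which projects to $\bz$ and $\bz'$ up to $e^{-C_2n+o(n)}$. By Step 3:
\begin{itemize}
\item[(I1)] At scale $C_2n$, and hence at coarser scales, $\xi^-$ and $\xi^+$ are independent and $\bx$ is full over them. In particular $\xi^+$ is independent of $\bx U$, and $\xi^-$ of $\bx\bar U$.
\end{itemize}

\medskip\noindent{\bf Step 4: a product structure.} Put $F=\bx U$, $X=\bx U_{<\theta}$ and $Y=\bx U_{>\theta}$. We claim:
\begin{itemize}
\item[(I2)] At scale $2n$, $X$ and $Y$ are independent given $F$.
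\end{itemize}
For the proof take $F,X,Y$ at scale $C_2n$. Let $m=C_1n$ and $w=\om_{[0,m)}$. By (S2), $w$ and $\om'_{[0,m)}$ determine each other up to entropy $o(n)$. The point $X$ consists of $\xi^-$, $\bz P_{w_\theta}$ and the flag of $Z$ given by $\bz'$. The last is full given $(\om,\bz)$, so conditioning on it costs $o(n)$. The same applies to $Y$. By \eqref{two} and stationarity,
$$\HH(w\mid X)+\HH(w\mid Y)\ge hm-o(n).$$

Let $\tilde\bx$ be a copy of $\bx$, conditionally independent given $(F,w)$, and put $\tilde X=\tilde\bx U_{<\theta}$. If $\bx=gZ_0$, then up to a negligible error $\tilde\bx=gu_1u_2Z_0$ with $u_1\in U_{>\theta}$ and $u_2\in U_{<\theta}$. Both geodesics pass within $o(n)$ of $x_m$, so $|a_m^{-1}u_ia_m|=o(n)$. The pair $(\tilde X,Y)$ determines the point $gu_1Z_0$ where the two cosets meet, and its geodesic also passes within $o(n)$ of $x_m$. So $\HH(w\mid\tilde X,Y)=o(n)$. By conditional independence,
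$$\II(\tilde X;Y\mid F)=\HH(w\mid F)-\HH(w\mid X)-\HH(w\mid Y)+\HH(w\mid\tilde X,Y)+o(n)=o(n).$$
Since $u_1$ is within $e^{-cm}$ of $1$, $\tilde X$ determines $X$ at scale $2n$. Finally, by (I1) the conditioning on $F$ can be coarsened to scale $2n$. This proves (I2).

\subsection{From independence to full dimension}

Between the scales $n$ and $2n$ the maps involved are linear. Choose a representative $g$ for each cell $[\bx]_n$, and write $\bx=g\exp(e^{-n}V)Z_0$, where $V$ lies in the sum $\mathfrak m$ of the root spaces outside $Z_0$. Let $J\supset Z_0$ be a subgroup with Lie algebra $\fj$. Given $[\bx]_n$, knowing $[\bx J]_{2n}$ amounts to knowing $V$ modulo $\fj$ to precision $e^{-n}$. Entropies of $V$ are always taken at this precision and conditioned on $[\bx]_n$.

Say that $V$ is {\bf full along} a subspace $\fd$ if $\HH(V\mid V\bmod\fd)=n\dim\fd-o(n)$. This passes to subspaces and to linear images. By the chain rule, it holds for $\fd$ as soon as it holds along each vector of a basis with distortion $e^{o(n)}$. Let $\fd$ be the largest $Z_0$-invariant subspace of $\mathfrak m$ along which $V$ is full. It is spanned by root vectors, since $A\subset Z_0$.

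\begin{lem}\label{transport}
If $J$ is one of $Z$, $Z_0\bar U$, $Z_0U_{<\theta}$, $Z_0U_{>\theta}$, then $\Ad(J)\fd\subset\fd+\fj$.
\end{lem}

\begin{proof}
Write $V=V'+V''$, where $V''\in\fj$ and $V'$ lies in the remaining root spaces. In each case the following hold up to $o(n)$.
\begin{itemize}
\item[(a)] $V'$ and $V''$ are independent.
\item[(b)] $[\bx]_n$ and $[\bx J]_{2n}$ are independent given $[\bx J]_n$.
\item[(c)] In the sense of relative entropy, the position of $\bx$ in the fiber over $\bx J$ is uniformly distributed, or is a dominant rational function of an independent non-concentrated flag.
\end{itemize}
For $Z$ and $Z_0\bar U$ these restate (I1). For $Z_0U_{<\theta}$ we have $\bx J=X$, and the position in the fiber is given by $Y$. By (I2), $Y$ is independent of $X$ given $F$. It is a function of $F$ and of $\xi^+$, which is independent of $F$ by (I1). This gives (b) and (c). It also gives (a), because $V''$ is part of the fine coordinate of $\xi^+$. The last case is symmetric.

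Take boundedly many copies $\bx_1=\bx,\bx_2,\dots,\bx_k$, conditionally independent given $[\bx J]_{2n}$. By (b), conditioning on all the cells $[\bx_i]_n$, rather than on one, changes the relevant entropies by $o(n)$. The representative of the $i$th cell is $gj_i$ with $j_i\in J$, up to $e^{-n+o(n)}$. Fullness for the $i$th copy shows that $V\bmod\fj$ is full along $\Ad(j_i)\fd$.

For large $k$ and generic $j_i$, these subspaces span $\Ad(J)\fd$ modulo $\fj$. By (c) and (E), they contain a basis of distortion $e^{o(n)}$ with high probability. So $V'$ is full along the projection of the span of $\Ad(J)\fd$. By (a), so is $V$. Maximality of $\fd$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ladders}]
Let $\Psi$ consist of the roots of $U$ together with the roots satisfying $\alpha(v)=0<\alpha(u_0)$. Give the latter slope $-\infty$. The sum $\fg_\Psi$ of their root spaces is the nilradical of a parabolic subalgebra with Levi subgroup $Z_0$. At least two slopes occur, since $u_0\perp v$. If $\alpha$ and $\alpha'$ have different slopes, the slope of $\alpha+\alpha'$ lies strictly between them. Let $\mathfrak s$ be the sum of the root spaces of least slope.

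{\em First, $\mathfrak s\subset\fd$.} If the least slope is $-\infty$, this follows from (I1). Otherwise $Z_0=Z$. Let $\theta_0$ be the least slope, let $\theta$ be slightly larger, and put $R^\pm=P_{\pm(u_0-\theta_0v)}\supset Q^\pm$. Apply Lemma \ref{holonomy} at scale $2n$, with $L_1=L\cap Q^+$ and $\bt=\bx L_1$. Here $\bt U^+=\xi^+$ is independent of $\eta^-$ by (I1). Also $\bt U^-$ is a function of $Y$, while $\eta^+$ is a function of $X$ and is independent of $F$. So these two are independent by (I2). Thus $\xi^+$ is full over $\eta^+$. The tangent space to that fiber is $\mathfrak s$, so with (I1) we get $\mathfrak s\subset\fd$.

{\em Second, let $E\in\fd$ and $E'$ be root vectors in $\fg_\Psi$ of different slopes. Then $[E,E']\in\fd$.} Indeed, one of the groups in Lemma \ref{transport} has $E'$ in its Lie algebra but not the root space of $[E,E']$.

Let $\mathfrak i\subset\fd$ be the span of all these brackets. It is $Z_0$-invariant, and it is an ideal of $\fg_\Psi$. To see this, let $E''$ be a root vector. If its slope differs from that of $[E,E']$, then $[E'',[E,E']]\in\mathfrak i$ by definition. If not, then
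$$[E'',[E,E']]=[[E'',E],E']+[E,[E'',E']],$$
and each term is the bracket of a root vector in $\fd$ with one of a different slope.

Choose a positive system containing $\Psi$, with nilradical $\mathfrak n$. A nonzero $\mathfrak n$-invariant subspace contains a nonzero vector killed by $\mathfrak n$, and all such vectors lie in the highest root space because $\fg$ is simple. If $\mathfrak i$ were zero, then $\mathfrak s$ and the sum of the other root spaces of $\Psi$ would both be $\mathfrak n$-invariant, which is impossible. So $\mathfrak i$ contains a highest root vector. That vector generates $\fg$ under the opposite minimal parabolic subalgebra, which lies in the Lie algebra $\mathfrak q^+$ of $Q^+$. By Lemma \ref{transport} for $Z$ and $Z_0\bar U$, the space $\fd+\mathfrak q^+$ is $Q^+$-invariant. So it is all of $\fg$.

It follows that $\HH([\xi^+]_{2n}\mid[\xi^+]_n)=n\dim U-o(n)$. Summing over dyadic scales gives $\HH([\xi^+]_n)=n\dim U-o(n)$. On the other hand, (S1) gives
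$$\HH([\xi^+]_{Cn})\le hn+Cn\dim U-\chi n+o(n).$$
Hence $h\ge\chi$.
\end{proof}

\section{Gluing geodesics}\label{sec:glue}

Assume from now on that $h<\chi$. We use Proposition \ref{ladders} to show that gluing can nearly be undone, and conclude that glued geodesics are again typical.

Let $\lev:Z\to\R$ be the homomorphism with $\lev(\exp w)=\langle w,v\rangle/|v|^2$ for $w\in\fa$. Given a frame $y$, let $b$ be the Busemann function of the ray $ya_to$, normalized so that $b(yz)=\lev(z)$ for $z\in Z$. We call $b(g)$ the {\bf level} of $g$. It is a Lipschitz function.

\begin{lem}\label{sep}
Every uniform set $\Omega_0$ has subsets $E$, of measure arbitrarily close to $\PP(\Omega_0)$, such that for each $C$ there is $D$ with the following property. Let $\om\in E$, $\om'\in\Omega_0$, $\gamma\in\G$, $y\in G$ and $z\in Z$ with $|\lev(z)|\le C$. Suppose that for $0\le t\le D|z|$, $ya_t$ is within $C$ of $y(\om)a_t$ and $yza_t$ is within $C$ of $\gamma y(\om')a_t$. Then $|\gamma|\le D$.
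\end{lem}

\begin{proof}
By Proposition \ref{ladders}, the Shannon--McMillan--Breiman theorem and the Borel--Cantelli lemma, almost every $\om$ begins with the side of an $\eps$-ladder for only finitely many widths. Let $E$ be a set on which these widths are bounded. If $|z|$ is large and $D\ge2/\eps$, the Cartan decomposition of $z$ in $Z$ and \eqref{track} produce an $\eps$-ladder of width $|z|+O(1)$. So $|z|$ is bounded, and hence so is $|\gamma|$.
\end{proof}

Call such a set $E$ {\bf separated}. Fix one, a finite set $\Sigma\subset\G$, and a compact set $\cK$ of pairs of opposite flags.

\begin{defn}
An {\bf $N$-chain} consists of $\om^0,\dots,\om^{k+1}\in E$, lengths $n_0=0$ and $n_1,\dots,n_k\in[N,2N]$, and $s_0,\dots,s_k\in\Sigma$, such that for $0\le i\le k$
$$\sigma^{n_i}\om^i\in E\qquad\text{and}\qquad\big(\xi^-(\sigma^{n_i}\om^i),\,s_i\xi^+(\om^{i+1})\big)\in\cK.$$
These pairs are its {\bf junctions}. Put $q_0=1$ and $q_{i+1}=q_ix_{n_i}(\om^i)s_i$. The {\bf product} of the chain is $g=q_{k+1}$, its {\bf ends} are $\eta^-=\xi^-(\om^0)$ and $\eta^+=g\xi^+(\om^{k+1})$, and its {\bf weight} is $e^{-h\sum n_i}$.
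\end{defn}

\begin{lem}\label{chain}
As $N\to\infty$, the following hold uniformly over all $N$-chains.
\begin{enumerate}
\item The ends are opposite, say $\eta^\pm=yQ^\pm$. Seen from $q_{i+1}s_i^{-1}$, they are within $o(1)$ of the $i$th junction.
\item For $1\le i\le k$ there is $e_i\in G$ with $q_iy(\om^i)e_i\in yZ$ such that, for each fixed $\theta>0$, the element $a_t^{-1}e_ia_t$ has size $o(N)$ for $0\le t\le n_i$, is bounded for $0\le t\le n_i-\theta N$, and is exponentially close to $1$ for $\theta N\le t\le n_i-\theta N$.
\item There is $C_0$ such that, among chains with given $\om^0,\om^{k+1},g$ and $q_i$, at most $C_0$ points $q_{i+1}$ have level in any given unit interval.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $q_{i+1}^{-1}\eta^+$ is close to $\xi^+(\om^{i+1})$, as it is for $i=k$. Then $s_iq_{i+1}^{-1}\eta^+=y(\sigma^{n_i}\om^i)uQ^+$ with $u\in U$ bounded. By \eqref{track}, $q_i^{-1}\eta^+=y(\om^i)a_{n_i}u'a_{n_i}^{-1}Q^+$ with $u'\in U$ of size $o(N)$. This is exponentially close to $\xi^+(\om^i)$, so the induction continues. The same induction from the left gives $q_i^{-1}\eta^-=y(\om^i)\bar uQ^-$ with $\bar u\in\bar U$ bounded. Now (1) follows, and (2) holds with $e_i=\bar ua_{n_i}u''a_{n_i}^{-1}$ for some $u''\in U$ close to $u'$.

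For (3), the case $i=k$ is trivial. Otherwise take two such chains whose points $q_{i+1}$ have nearly equal levels. By (2) their lengths $n_i$ differ by $o(N)$. So their frames $q_{i+1}y(\om^{i+1})e_{i+1}\in yZ$ differ by some $z\in Z$ with $|z|=o(N)$ and $\lev(z)=O(1)$. Apply Lemma \ref{sep} to the two pieces that start there.
\end{proof}

Consider a family of chains with common $\om^0$ and $\om^{k+1}$ and with distinct sequences of words. Suppose that $g$ and $q_i$ always leave at most $m$ choices for $q_{i+1}$. Since $\ell(g)\le\sum n_i+Ck$, Lemma \ref{poly} shows that
\begin{equation}\label{weight}
\text{the total weight of the family is at most }(Cm)^k(Nk)^C,
\end{equation}
where $C$ depends only on $S$ and $\Sigma$.

Let $A_n$ be the set of words $\om_{[0,n)}$ with $\om\in E$ and $\sigma^n\om\in E$.

\begin{lem}\label{count}
\begin{enumerate}
\item $\sum_{n\le N}|A_n|e^{-hn}\le CN$ for all $N$.
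\item For each $c>0$ there is $c'>0$ with the following property. If $E^-,E^+\subset E$ have measure at least $c$, and $N$ is large in terms of $E^-$, then
$$\sum_{n=N}^{2N}e^{-hn}\,\#\{\om_{[0,n)}:\om\in E^+,\ \sigma^n\om\in E^-\}\ge c'N.$$
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{connect}, for suitable $\Sigma$ and $\cK$ any $k$ words from $\bigcup_{n=N}^{2N}A_n$ can be joined into a chain. By Lemma \ref{chain}(3), \eqref{weight} holds with $m=O(N)$. Taking $k$th roots and letting $k\to\infty$ gives $\sum_{n=N}^{2N}|A_n|e^{-hn}\le CN$. This implies (1).

For (2), let $I_n=-\log\PP(\om_{[0,n)}\mid\om_{<0})-hn$. This is a Birkhoff sum of an integrable function of mean zero. Choose $\om$ at random in $E$, choose $j$ uniformly in $[1,2N]$, and let $n$ be the $j$th return time to $E$. By Kac's formula $\mathbb E[I_n]=0$ and $\mathbb E[n]\le CN$. For $t>0$, (1) gives
$$\Pr(I_n>t)\le\Pr(n>Ne^{t/2})+\frac CN\sum_{m\le Ne^{t/2}}|A_m|e^{-hm-t}\le Ce^{-t/2}.$$
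So the positive part of $I_n$ has bounded mean, and therefore so does the negative part. Hence
$$\sum_{n\le2N}\PP(\om\in E,\ \sigma^n\om\in E,\ I_n<-t)\le CN/t.$$
By the mean ergodic theorem, $\sum_{n=N}^{2N}\PP(\om\in E^+,\sigma^n\om\in E^-)\ge c^2N/2$. For large $t$, at least half of this comes from the events $I_n\ge-t$, to which a single word contributes at most $e^{t-hn}$. This proves (2).
\end{proof}

Let $\nu$ be the law of $(\xi^-,\xi^+)$ under $\PP$.

\begin{prop}\label{ac}
Let $s\in\G$, and let $\om,\om'$ be independent with law $\PP$. The law of $(\xi^-(\om),s\xi^+(\om'))$ is absolutely continuous with respect to $\sum_{\gamma\in\G}\gamma\nu$.
\end{prop}

\begin{proof}
The two flags are almost surely opposite, by Proposition \ref{nonconc}. So if the claim fails, the pair lies with positive probability in a compact set $\cK_0$ of opposite pairs such that $\nu(\gamma\cK_0)=0$ for all $\gamma$. Take the separated set $E$ large. Then there are $c>0$ and $E^-\subset E$ of measure at least $c$ such that, for each $\om\in E^-$, the $\om'\in E$ that put the pair in $\cK_0$ have measure at least $2c$. Enlarge $\Sigma$ and $\cK$ to contain $s$ and $\cK_0$.

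Fix $\theta>0$. Let $E'$ be a separated subset of a uniform set containing $E$, with $\PP(E')>1-\theta$. Let $D$ be its constant in Lemma \ref{sep}, for a value of $C$ large in terms of $E,E',\Sigma$ and $\cK$. Choose an open set $O\supset\bigcup_{|\gamma|\le D+|s|}\gamma\cK_0$ with $\nu(O)<\theta$. Call a time $t$ exceptional for $\om$ if $\sigma^t\om\notin E'$ or the flags of $\sigma^t\om$ lie in $O$. The set $E_N$ of $\om$ with at most $5\theta N$ exceptional times in $[0,2N]$ has measure tending to $1$.

Build chains from left to right, starting from a fixed $\om^0\in E^-$. At each step use Lemma \ref{count}(2) to choose the next word, and choose for it a representative $\om^i\in E\cap E_N$ that ends in $E^-$ and forms a junction in $\cK_0$ through $s$. At the end, join to a fixed $\om^{k+1}$ by an element of $\Sigma$. The resulting family has total weight at least $(c'N)^k$, where $c'$ does not depend on $\theta$.

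Now fix $g$ and $q_i$, with $1\le i<k$. Among the compatible chains take one with $q_{i+1}$ of the highest level, and let $p_t=q_ix_t(\om^i)$ be its $i$th piece. Consider any candidate $q$ for $q_{i+1}$. Unless its level is among the top $3\theta N$, there is $t\in[\theta N,n_i-2\theta N]$ such that $p_t$ and $q$ have the same level up to a constant. Suppose $\sigma^t\om^i\in E'$. Then Lemmas \ref{chain}(2) and \ref{sep} give $|p_t^{-1}q|\le D$. Seen from $p_t$, the ends are within $o(1)$ of the flags of $\sigma^t\om^i$. Seen from $qs^{-1}$, they are within $o(1)$ of $\cK_0$. So the flags of $\sigma^t\om^i$ lie in $O$. In every case, then, $t$ is exceptional.

Thus the candidates occupy $O(\theta N)$ unit intervals of levels, and \eqref{weight} holds with $m=CC_0\theta N$. Letting $k\to\infty$ gives $c'\le C\theta$ with $C$ independent of $\theta$. This is false for small $\theta$.
\end{proof}

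\section{Completing the proof}\label{sec:end}

\begin{proof}[Proof of Lemma \ref{key}]
By Lemma \ref{haar} we may assume $h<\chi$. Fix a uniform set $E_0$ of measure more than $0.999$. Let $c_0$ bound the change of level over one letter. By \eqref{track} there is $C_1$ such that, along any path, at most $C_1$ of the times $t$ with $\sigma^t\om\in E_0$ have level in a given interval of length $2c_0$. Let $E$ be a separated subset of a uniform set containing $E_0$, with $\PP(E)>1-1/(1000C_1)$. Let $R$ be a large integer. The constants $C,c$ below do not depend on $R$.

Let $\om,\om'$ have law $\PP$ and let $s$ have law $\mu_S^{*R}$, all independent. By Proposition \ref{ac} there are random $\gamma\in\G$ and $\om''\in\Omega$ such that
$$\gamma\xi^-(\om'')=\xi^-(\om),\qquad\gamma\xi^+(\om'')=s\xi^+(\om'),$$
and $\om''$ has law $\phi\PP$ for some density $\phi$. Put $y=\gamma y(\om'')$.

\medskip\noindent{\bf Step 1: the two paths are usually close.} We claim there is a finite symmetric set $F\subset\G$, independent of $R$, with the following property. Almost surely, for all large $N$, at least $0.99N$ of the $t\in[1,N]$ satisfy
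\begin{equation}\label{near}
\gamma x_t(\om'')\in s\,x_j(\om')F\quad\text{for some }j\in[1,2N],
\end{equation}
and at least $0.99N$ of them satisfy
\begin{equation}\label{near2}
\gamma x_{-t}(\om'')\in x_{-j}(\om)F\quad\text{for some }j\in[1,2N].
\end{equation}
For each large $t$ choose $j=t+o(t)$ so that the two points have levels within $c_0$ of each other. Each $j$ serves at most $C_1$ times $t$ at which $\om''$ is in $E_0$. So by the ergodic theorem, for $99\%$ of the $t$ the first path is in $E_0$ and the second is in $E$.

The frame $sy(\om')$ has the same forward flag as $y$. So from a large time $j$ onward, the geodesic of the frame of the second path stays within $1$ of one with frame in $yZ$. The frame $y(\om)$ has the same backward flag as $y$, so the same is true from time $-j$ for a duration $j/2$. In both cases the distance between the two paths is $o(t)$. Lemma \ref{sep} now gives the claim.

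\medskip\noindent{\bf Step 2: many words of small norm.} Take $N$ large in terms of $R$. Let $\lambda(w)$ be the expected number of pairs $(t',t)\in[1,N]^2$ such that $t$ satisfies \eqref{near}, $t'$ satisfies \eqref{near2}, and $\om''_{[-t',t)}=w$. Then $\lambda$ has mass at least $0.97N^2$. Let $p$ be the sum of the laws of $x_j$ for $1\le j\le2N$. A geodesic visits each point at most once, so $\lambda\le1_F*p*\mu_S^{*R}*p*1_F$. Hence
$$\|\lambda\|_*\le C\beta^RN^2.$$

Let $\lambda_0(w)$ be $\PP(w)$ times the number of pairs in $[1,N]^2$ with sum $\ell(w)$. It has mass $N^2$. By stationarity and the mean ergodic theorem for $\phi$, the positive part of $\lambda-\lambda_0$ has mass $o(N^2)$. Let $W$ be the set of words $w\in\bigcup_nA_n$ such that
$$\lambda(w)\ge\lambda_0(w)/2,\qquad N/4\le\ell(w)\le7N/4,\qquad\PP(w)\ge ce^{-h\ell(w)}.$$
Each of the first two conditions excludes $\lambda_0$-mass at most $0.07N^2$. By Lemma \ref{count}(1), for small $c$ the remaining conditions exclude at most $0.03N^2$. Therefore
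\begin{equation}\label{W}
\sum_n\PP\big(\om\in E,\ \sigma^n\om\in E,\ \om_{[0,n)}\in W\big)\ge0.7N,\qquad\|e^{-h\ell}1_W\|_*\le C\beta^RN.
\end{equation}

\medskip\noindent{\bf Step 3: iteration.} With $N$ now fixed, put
$$q=e^{-h\ell}\,\frac N{(N+\ell)^2}\,\big(1_{\bigcup A_n}+\beta^{-R}1_W\big).$$
By Lemma \ref{count}(1) and \eqref{W}, $\|q\|_*\le C$. Let $k$ be large and $M=4Nk$. For $w\in S_M$ define
$$\Phi(w)=\sum e^{h\ell(w_1\cdots w_k)}q(w_1)\cdots q(w_k),$$
the sum being over all ways of cutting $w$ as $w_1\cdots w_kw'$. By Lemma \ref{poly}, $\|\Phi\|_*\le M^CC^ke^{hM}$.

Take $\om\in E$, and cut it after $j_1$ returns to $E$, then after $j_2$ further returns, and so on, where the $j_i$ are independent and uniform in $[1,2N]$. The blocks form a stationary ergodic sequence. Their mean length is less than $3N$, and by \eqref{W} each lies in $W$ with probability at least $1/3$. So for most $\om\in E$, at least half of the $(2N)^k$ choices give total length at most $M$ and at least $k/4$ blocks in $W$. By concavity of the logarithm, $\prod_i(1+\ell(w_i)/N)\le5^k$ for these choices. Hence
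$$\Phi(\om_{[0,M)})\ge\tfrac12(2/25)^k\beta^{-Rk/4}.$$
The set $W'\subset S_M$ where this bound holds has $\PP(W')>1/4$, and
$$\|1_{W'}\|_*\le2M^C(C\beta^{R/4})^ke^{hM}.$$
Choose $R$ so that $C\beta^{R/4}<1$, and let $k\to\infty$. This shows that $\PP$ is contracting.
\end{proof}

\section{Open problems}

The remaining step for a non-cocompact lattice is condition (P). The marker in Lemma \ref{cosets} cannot supply it, because a subgroup with a unipotent radical can contain a horospherical subgroup, and then Step 2 fails.

Theorem \ref{main} reaches $L\log L$. Does it hold in $L^1$? This is the analogue for word metrics of the question on spectral gap in \cite{BB}. Finally, the theorem says nothing about isometric actions. Do the averages $\mathsf A_nf$ converge in every action when $n$ is restricted to a suitable residue class?

\end{document}
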